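# The first-order theory of $\mathbb F_q((t))$ via Néron desingularization over maximal fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the decision problem for the full first-order theory of $\mathbb F_q((t))$. We reduce it to one statement of commutative algebra: Néron's desingularization theorem, with the complete discretely valued base field replaced by a maximal valued field. If this statement holds, then $\mathbb F_q((t))$ is decidable, all its definable sets are Diophantine, and its theory is axiomatized by the obvious axioms together with Kuhlmann's optimal approximation property for additive polynomials. We do not prove the desingularization statement, so these conclusions are conditional. The reduction is unconditional and applies to valuations of arbitrary rank. Its main tool transfers optimal approximation from additive polynomials to actions of unipotent groups.

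## 1. Introduction

Garreta, Miasnikov and Ovchinnikov [GMO] reduced the Diophantine problem in rings of integers of global fields to the same problem in large classes of finitely generated rings. They singled out $\mathbb Q$, $\mathbb C(t)$ and $\mathbb F_p((t))$ as outstanding open cases. Undecidability has since been proved for all rings of algebraic integers [KP, ABHS], and announced for $\mathbb Q$ and all number fields [OAI, BB]. This paper concerns $\mathbb F_q((t))$, where $q$ is a power of $p$.

Denef and Schoutens [DS] showed that resolution of singularities implies decidability of the existential theory of $\mathbb F_q((t))$ with a constant for $t$. Anscombe, Dittmann and Fehm [ADF] weakened the hypothesis. Without the constant, the existential theory is decidable unconditionally [AF1]. See [AF2, Di] for recent developments. These results concern existential sentences. We know of no earlier derivation of decidability of the full theory from a desingularization statement.

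There is a specific obstacle. Kuhlmann [K1] showed that the obvious axioms for $\mathbb F_q((t))$ are incomplete, because they miss properties of additive polynomials. Say that a valued field $(K,v)$ has *optimal approximation* if, for every $a\in K$ and every additive polynomial $P\in K[Y_1,\dots,Y_m]$, the set $\{v(a+P(y)) : y\in K^m\}$ has a maximum in $vK\cup\{\infty\}$. Van den Dries and Kuhlmann [DK] proved this for $\mathbb F_q((t))$.

Let $T_q$ be the recursive theory saying that $(K,v)$ is a henselian defectless field of characteristic $p$ with optimal approximation, that its residue field is $\mathbb F_q$, and that its value group is a $\mathbb Z$-group with least positive element $v(t)$. The valuation ring is definable from $t$, so we regard $T_q$ as a theory in the language of rings with a constant for $t$.

We consider the following statement.

> **(N)** Let $M$ be a maximal valued field of characteristic $p$ with divisible value group. Let $N/M$ be a finitely generated valued field extension with the same value group and with separable residue field extension. Then $\mathcal O_N$ is a filtered colimit of smooth $\mathcal O_M$-algebras.

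With value group $\mathbb Z$ in place of a divisible group, this is Néron's theorem [BLR, §3.6]. For Abhyankar extensions it follows from [KK]. It is a weak form of local uniformization, since the smooth algebras may have any dimension and need not embed in $\mathcal O_N$.

**Theorem 1.1.** *Assume* (N). *Then $T_q$ is complete and model complete. Consequently:*

1. *The first-order theory of $\mathbb F_q((t))$, with a constant for $t$, is decidable.*
2. *Every definable subset of $\mathbb F_q((t))^n$ is Diophantine.*
3. *The henselization $\mathbb F_q(t)^h$ is an elementary subfield of $\mathbb F_q((t))$.*

**Corollary 1.2.** *Assume* (N). *Then the set of sentences true in all the finite rings $\mathbb F_q[t]/(t^n)$, $n\ge1$, is decidable.*

I have not been able to prove (N), and I do not know whether it follows from resolution of singularities over fields. So this paper does not settle the decidability of $\mathbb F_q((t))$. What it proves unconditionally is the following reduction, from which Theorem 1.1 follows.

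**Theorem 1.3.** *Let $(K,v)$ be a henselian defectless field of characteristic $p$ with optimal approximation, nontrivial divisible value group and infinite residue field. Let $(L,v)$ be an extension such that $Kv$ is existentially closed in $Lv$. Suppose that an affine $K$-variety of dimension at most $d$ has a point in $L$ but none in $K$. Then* (N) *fails for an extension of transcendence degree at most $d$.*

**From additive polynomials to discs.** We choose a point $x$ of least transcendence defect and try to move it along a disc so as to lower the defect. Induction on the defect, with a disc enlarged around a point of type 4, is familiar from the work of Kedlaya [Ke] and Temkin [Te].

After a coarsening and a base change, every finite-dimensional space of functions has an orthogonal basis. If the resulting extension is not Abhyankar, then (N) supplies the disc. If it is Abhyankar, then (N) gives no information, and this is where Kuhlmann's obstacle lies. In that case we use optimal approximation to produce an action of $\mathbb G_a$ on the special fibre of a model, and an orbit lifts to the required disc. The argument rests on Tits's normal form for additive polynomials [CGP, Appendix B]. A valued version of that normal form is also used in [DK].

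## 2. Preliminaries

### 2.1. Valued fields

For a valued field $(K,v)$ we write $vK$, $Kv$, $\mathcal O_K$ and $\operatorname{gr}K$ for the value group, residue field, valuation ring and associated graded ring.

Let $F/K$ be an extension of valued fields. Nonzero elements $f_i\in F$ are *orthogonal* over $K$ if $v(\sum c_if_i)=\min v(c_if_i)$ for all $c_i\in K$. Equivalently, their initial forms are linearly independent over $\operatorname{gr}K$. The extension is *separated* if every finite-dimensional $K$-subspace of $F$ has an orthogonal basis. In a finite-dimensional space with an orthogonal basis, every subspace has one, and every vector has a best approximation in every subspace.

For $F/K$ finitely generated, the *transcendence defect* is
$$\operatorname{trdeg}(F/K)-\operatorname{trdeg}(Fv/Kv)-\dim_{\mathbb Q}\big((vF/vK)\otimes\mathbb Q\big).$$
It is nonnegative and additive in towers. The extension is *Abhyankar* if it is zero.

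We use the following known facts.

* **(F1)** If $(K,v)$ is henselian and defectless and $u$ is a coarsening of $v$, then so are $(K,u)$ and $Ku$ with the valuation induced by $v$ (see [K2]).
* **(F2)** Let $K$ be henselian and defectless and $F/K$ Abhyankar. If $vK$ and $Kv$ are existentially closed in $vF$ and $Fv$, then $K$ is existentially closed in $F$ [K3].
* **(F3)** A finitely generated torsion-free algebra over a valuation ring is finitely presented [RG].

**Lemma 2.1.** *Let $(K,v)$ be henselian and defectless with divisible value group, and let $(L,v)$ be an extension with $Lv/Kv$ regular. Then $Lu/Ku$ is regular for every coarsening $u$ of $v$. In particular $L/K$ is regular.*

*Proof.* By (F1), every finite extension of $Ku$ has a basis whose residues are linearly independent over $Kv$. These residues remain independent over $Lv$. So the basis remains independent over $Lu$. ∎

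### 2.2. Henselian power series

Let $\mathcal O$ be a henselian valuation ring with maximal ideal $\mathfrak m$ and residue field $\kappa$. We write $\mathcal O\langle s_1,\dots,s_d\rangle$ for the henselization of $\mathcal O[s_1,\dots,s_d]$ at $(\mathfrak m,s_1,\dots,s_d)$.

**Lemma 2.2.** *Every nonzero element of $R=\mathcal O\langle s_1,\dots,s_d\rangle$ has the form $br$ with $b\in\mathcal O$ and $r\notin\mathfrak mR$. Hence $R$ embeds in $\mathcal O[[s_1,\dots,s_d]]$, and the value of $b$ is the least value of a coefficient of $br$.*

*Proof.* The element $a$ lies in a local algebra $R_0$ that is essentially étale over $\mathcal O[s_1,\dots,s_d]$. The localization of $R_0$ at the prime $\mathfrak mR_0$ is essentially étale over the Gauss valuation ring. It is therefore a valuation ring with the same value group as $\mathcal O$. Thus $ac=bc'$ with $b\in\mathcal O$ and $c,c'\notin\mathfrak mR_0$. By [EGA, 11.3.7], $c$ is not a zero divisor on $R_0/bR_0$. So $a=br$ with $r\notin\mathfrak mR_0$. The rest follows because $R/\mathfrak mR$ embeds in $\kappa[[s_1,\dots,s_d]]$. ∎

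**Lemma 2.3.** *Let $(K,u)$ be henselian and defectless with divisible, possibly trivial, value group. Let $F/K$ be a finitely generated Abhyankar extension with $Fu/Ku$ regular. Then $F=K(y,\eta)$, where $y=(y_1,\dots,y_d)$ is a transcendence basis whose monomials are orthogonal over $K$, and $\eta$ is a root of a monic $H\in\mathcal O_{K(y)}[Z]$ with $H'(\eta)$ a unit.*

*Let $\tau(f)=\sum_\alpha D_\alpha(f)s^\alpha$ be the Taylor expansion of $f\in F$ under $y_i\mapsto y_i(1+s_i)$. Then:*

1. *$\tau(f)/f\in\mathcal O_{F^h}\langle s_1,\dots,s_d\rangle$ for all $f\neq0$.*
2. *If $f_1,\dots,f_m$ are orthogonal over $K$, then the matrix $(D_{\alpha_i}(f_j)/f_j)$ is invertible over $\mathcal O_F$ for some $\alpha_1,\dots,\alpha_m$.*
3. *$F/K$ is separated.*

*Proof.* See the appendix. ∎

### 2.3. Notation and conventions

**1.** To *adjoin a variable $\sigma$ of value $\gamma$* means to put $v(\sum a_i\sigma^i)=\min(v(a_i)+i\gamma)$. The residue field then undergoes a purely transcendental, possibly trivial, extension. If only the value under a coarsening is prescribed, we choose any lift of it.

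**2.** A *split* unipotent group is a successive extension of copies of $\mathbb G_a$.

**3.** Let $P=\sum P_i(Y_i)$ be an additive polynomial with all $P_i\ne0$. Its *principal part* is the sum of the leading terms of the $P_i$. It is *anisotropic* if it has no nontrivial zero over the ground field.

**4.** The letter $C$ denotes a positive integer that may grow from one occurrence to the next. It never depends on the small parameters $\varepsilon,\varepsilon'$.

## 3. From additive polynomials to unipotent groups

In this section $(K,u)$ is a henselian field of characteristic $p$ with optimal approximation, divisible value group and residue field $\kappa$. We fix an ordered $\mathbb Q$-vector space $\widehat\Gamma\supseteq uK$ and a decomposition $\widehat\Gamma=uK\oplus\Gamma'$ as vector spaces. The letters $\varepsilon,\varepsilon',\delta$ denote positive elements of $\widehat\Gamma$.

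### 3.1. Weights

A *weighted affine space* is an affine space whose coordinates carry weights $\omega_i\in\Gamma'$. The weights define an action of a split torus, and *homogeneous* means equivariant for that action. For a point $a$ put
$$\mu(a)=\min_i\,(u(a_i)-\omega_i).$$
We call $a$ *integral* if $\mu(a)\ge0$, and *$\varepsilon$-integral* if $\mu(a)\ge-\varepsilon$.

An integral $K$-point has a *reduction* $\bar a$. Take residues in the coordinates of weight $0$, and put $0$ in the others. In the latter coordinates $u(a_i)>\omega_i$, because $\omega_i\notin uK$.

A homogeneous polynomial map with coefficients in $\mathcal O_K$ takes $\varepsilon$-integral points to $C\varepsilon$-integral points. If all its coefficients have value at least $\delta$, the images satisfy $\mu\ge\delta-C\varepsilon$.

**Lemma 3.1.** *Let $P$ be a homogeneous additive polynomial over $\mathcal O_K$ whose principal part has anisotropic reduction. If $P(y)$ is $\varepsilon$-integral and $y\in K^m$, then $y$ is $\varepsilon$-integral.*

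*Proof.* Let $\sum c_iY_i^{q_i}$ be the principal part, and let $\omega_i$ be the weight of $Y_i$. Suppose $\mu(y)<0$, and put $\nu=\min_i q_i(u(y_i)-\omega_i)\le\mu(y)$. Every non-leading term of $P(y)$ has $\mu>\nu$.

The leading terms with $\mu=\nu$ do not cancel. Indeed, put $q=\max q_i$. As $uK$ is divisible, there is $b\in K$ such that $y_i/b^{q/q_i}$ is a unit for each of these terms, and anisotropy applies. Hence $\mu(P(y))=\nu\le\mu(y)$. ∎

**Lemma 3.2.** *Let $S$ be a split unipotent $\kappa$-group with an action of a split torus. Then $S$ is equivariantly isomorphic, as a variety, to a weighted affine space. Moreover, every homogeneous homomorphism $\chi:S\to\mathbb G_a$ factors as $P\circ\pi$, where:*

1. *$\pi:S\to\mathbb G_a^m$ is a homogeneous surjective homomorphism with split kernel;*
2. *$\pi$ has a homogeneous section $\theta$ as a map of varieties;*
3. *$P$ is a homogeneous additive polynomial with anisotropic principal part.*

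*Here $m=0$ if $\chi=0$.*

*Proof.* We use the structure theory in [CGP, Appendix B]. Let $S_1$ be the subgroup generated by commutators and $p$-th powers. It is a proper subgroup if $S\neq1$. It is dominated by an affine space, hence split.

The quotient $S/S_1$ is split, commutative and killed by $p$, so it is a vector group. It has additive coordinates in which the torus acts diagonally [CGP, §B.4]. By induction, $S$ has a torus-stable subnormal series with quotients $\mathbb G_a$. Equivariant $\mathbb G_a$-torsors over affine schemes are equivariantly trivial, since tori are linearly reductive. This proves the first assertion, and it gives (2) once (1) is known.

The map $\chi$ factors through a homogeneous additive polynomial on $S/S_1$. Suppose its principal part $\sum c_iY_i^{q_i}$, taken over the variables that occur, has a nontrivial zero $a$. Choose $k$ with $a_k\ne0$ and with $q_k$ maximal subject to this. Substitute
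$$Y_k\mapsto a_kY_k,\qquad Y_i\mapsto Y_i+a_iY_k^{q_k/q_i}\quad(i\ne k,\ a_i\ne0).$$
This automorphism is homogeneous and lowers $\sum q_i$. After finitely many steps the principal part is anisotropic. Let $\pi$ be the projection onto the variables that still occur. ∎

### 3.2. Approximate frames

Fix $\gamma_1,\dots,\gamma_n\in\Gamma'$. Let $U$ be the group of lower unitriangular $n\times n$ matrices, where the entry $(i,j)$ has weight $\gamma_i-\gamma_j$. Let $V$ be a weighted affine space on which $U$ acts by lower unitriangular matrices. We assume that the action is homogeneous and defined over $\mathbb F_p$.

**Proposition 3.3.** *Let $\xi\in V(K)$. Let $\mathcal F_\varepsilon\subseteq U(K)$ be nonempty sets, shrinking as $\varepsilon$ decreases, such that for all $h,h'\in\mathcal F_\varepsilon$:*

* *$kh\in\mathcal F_{2\varepsilon}$ for every $\varepsilon$-integral $k\in U(K)$;*
* *$h'h^{-1}$ and $h\xi$ are $C\varepsilon$-integral.*

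*Then there are a split subgroup $S\le U_\kappa$, an integral vector $\xi_0\in V(K)$ and $\delta>0$ such that:*

1. *$S$ fixes $\bar\xi_0$;*
2. *every $\mathcal F_\varepsilon$ contains an $h$ with $\mu(h\xi-\xi_0)\ge\delta$;*
3. *if $S=1$, then $\bigcap_\varepsilon\mathcal F_\varepsilon\neq\emptyset$.*

*Proof.* A finitely generated subfield $\kappa_0\subseteq\kappa$ is separably generated over $\mathbb F_p$. By Hensel's lemma it lifts to a subfield of $\mathcal O_K$. A tilde denotes transport along such a lift.

The group $U$ acts on the first $j$ coordinates of $V$. We prove the following by induction on $j$.

> $(*)_j$ There are a torus-stable split subgroup $S\le U_\kappa$ and a vector $b\in\kappa^j$ that is fixed by $S$ and zero in the coordinates of nonzero weight. There are also a lift of a finitely generated field of definition of $S$ and $b$, a coset $\mathcal C=\tilde S(K)h_*$, and $\delta>0$, such that every $\mathcal C\cap\mathcal F_\varepsilon$ contains an $h$ with $\mu\big((h\xi)_{\le j}-\tilde b\big)\ge\delta$.

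For $j=0$ take $S=U$. For $j=\dim V$ we obtain the proposition with $\xi_0=\tilde b$, since $\mathcal C$ is a single point if $S=1$.

*Step 1: changing the lift.* We may enlarge the field of definition and choose a new lift. Indeed, fix homogeneous coordinates on $S$ by Lemma 3.2. On the finitely many coefficients involved, the two lifts differ by elements of value at least some $\delta'>0$.

Take $h_0\in\mathcal C\cap\mathcal F_\varepsilon$ as in $(*)_j$, with $\varepsilon$ small compared with $\delta$ and $\delta'$. For $\varepsilon'\le\varepsilon$ take $sh_0\in\mathcal C\cap\mathcal F_{\varepsilon'}$. Then $s$ is $C\varepsilon$-integral. Let $s'$ be the point of the new lift of $S$ with the same coordinates as $s$. Then $s's^{-1}$ is integral, so $s'h_0\in\mathcal F_{2\varepsilon'}$. Moreover $s'$ is $C\varepsilon$-integral and fixes the new lift of $b$. Thus $(*)_j$ holds for the new lift and the coset of $h_0$, with $\min(\delta,\delta')-C\varepsilon$ in place of $\delta$.

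The same argument applies if the congruence in $(*)_j$ is known with any fixed integral vector reducing to $b$ in place of $\tilde b$.

*Step 2: an additive equation.* Assume $(*)_j$. On vectors whose first $j$ coordinates are $b$, an element $s\in S$ adds some $\chi(s)$ to the next coordinate. The map $\chi$ is a homogeneous homomorphism. Take $P,\pi,\theta$ from Lemma 3.2 and put $S'=\ker\pi$. By Step 1 we may lift all of these.

Fix $\varepsilon$ small compared with $\delta$, and fix $h_0\in\mathcal C\cap\mathcal F_\varepsilon$ as in $(*)_j$. Put $a=(h_0\xi)_{j+1}$. Every $C\varepsilon$-integral $s\in\tilde S(K)$ satisfies
$$\mu\Big((sh_0\xi)_{\le j+1}-\big(\tilde b,\ a+\tilde P(\tilde\pi s)\big)\Big)\ \ge\ \delta/2.\tag{1}$$

For $\varepsilon'\le\varepsilon$ choose $sh_0\in\mathcal C\cap\mathcal F_{\varepsilon'}$ and put $y=\tilde\pi s$. Then $s$ is $C\varepsilon$-integral and $sh_0\xi$ is $C\varepsilon'$-integral. By (1), $a+\tilde P(y)$ is $C\varepsilon'$-integral.

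*Step 3: optimal approximation.* Choose $y_0\in K^m$ maximizing $u(a+\tilde P(y_0))$. By Step 2, the element $a+\tilde P(y_0)$ is $C\varepsilon'$-integral for every $\varepsilon'$. Hence it is integral. It follows that $\tilde P(y_0-y)$ is $C\varepsilon'$-integral. By Lemma 3.1, so are $y_0-y$ and $k=\tilde\theta(y_0-y)$.

Thus $ksh_0\in\mathcal F_{C\varepsilon'}$ and $\tilde\pi(ks)=y_0$. In particular $ksh_0$ lies in the coset
$$\mathcal C'=\tilde S'(K)\,\tilde\theta(y_0)h_0,$$
which does not depend on $\varepsilon'$. By (1), the first $j+1$ coordinates of $ksh_0\xi$ differ from the fixed integral vector $(\tilde b,\,a+\tilde P(y_0))$ by a vector with $\mu\ge\delta/2$. The group $S'$ fixes the reduction of this vector. By Step 1, $(*)_{j+1}$ holds. ∎

## 4. Systems of equations over fields with optimal approximation

In §§4.1–4.5 we prove Theorem 1.3. Replacing $K$ by an elementary substructure over which the variety is defined, we assume that $K$ is countable.

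### 4.1. Solutions of least defect

Call a valued extension $(E,v)$ of $K$ *admissible* if $Kv$ is existentially closed in $Ev$. This property passes to intermediate fields, ultrapowers and henselizations. It also survives adjoining variables, because $Kv$ is infinite.

Among the points of our variety in admissible extensions, choose $x$ such that $F=K(x)$ has least transcendence defect. By (F2), this defect is positive. We may assume that $d=\operatorname{trdeg}(F/K)$.

Choose $z_1,\dots,z_r\in F$ consisting of lifts of a transcendence basis of $Fv/Kv$, together with elements whose values form a basis of $(vF/vK)\otimes\mathbb Q$. By Lemma 2.1, $F$ is the function field of a smooth, geometrically integral affine variety $X$. We choose $X$ so that $K[X]$ contains the coordinates of $x$ and the $z_i^{\pm1}$.

Let $(E,v)$ be a henselian admissible extension of $F$, and let $u$ be a coarsening of $v$ on $E$. Let $\mathcal O$ be the valuation ring of $u$, and put $R=\mathcal O\langle s\rangle$. A *disc over $(E,u)$* is a $K$-algebra homomorphism
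$$\varphi:K[X]\to R\otimes_{\mathcal O}E\subseteq E[[s]]$$
such that $\varphi(f)$ has constant term $f$ for all $f$, and $\varphi(z_i)\in z_iR$ for all $i$.

**Lemma 4.1.** *For every disc $\varphi$ and every nonzero $f\in K[X]$, the element $\varphi(f)/f$ is a unit of $R$.*

*Proof.* The constant term of $\varphi(f)/f$ is $1$, so it suffices to show that it lies in $R$. Suppose not. By Lemma 2.2, $\varphi(f)=br_0$ with $r_0\in R\setminus\mathfrak mR$ and $u(b)<u(f)$. Then the reduction of $r_0$ in $Eu[[s]]$ has order $j\ge1$.

Extend $v$ to $E(s)$ by composing three valuations: the Gauss extension of $u$, the $s$-adic valuation on $Eu(s)$, and the valuation induced by $v$ on $Eu$. The residue field is still $Ev$, so the henselization $E'$ is admissible. The ring $R$ maps to $E'$, and $\varphi$ gives a point $x'\in X(E')$.

Each $z_i(x')/z_i$ is a $1$-unit. The value of $f(x')$ lies in $j\,v(s)+vE$, hence outside $vE\otimes\mathbb Q$. So $K(x')$ has transcendence defect at most $d-r-1$. The same bound holds for the image of $x'$ in the original variety, contrary to the choice of $x$. ∎

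### 4.2. Choice of a coarsening

Let $W\subseteq F$ be a finite-dimensional $K$-subspace and let $f\in F\setminus W$. The values $v(f-w)$, $w\in W$, generate an initial segment of $vF\otimes\mathbb Q$. Its stabilizer under translation is a convex subgroup $\Delta(W,f)$.

Let $\Delta$ be the union of all the $\Delta(W,f)$. Let $u$ be the coarsening of $v$ by $\Delta$, and put $\Gamma=uF\otimes\mathbb Q$. By construction, for all $W$, $f$ and all positive $\varepsilon\in\Gamma$, there is $w_0\in W$ with
$$u(f-w)\le u(f-w_0)+\varepsilon\quad\text{for all }w\in W.\tag{2}$$

**Lemma 4.2.** *The extension $(F,u)/(K,u)$ is not Abhyankar. In particular $\Gamma\ne0$.*

*Proof.* This is clear if $\Delta=0$. Suppose that $\Delta\ne0$ and that the extension is Abhyankar. Take $y$, $\tau$ and $D_\alpha$ from Lemma 2.3. Adjoin to $F$ variables $c_1,\dots,c_d$ of $v$-value $0$, and let $E$ be the henselization.

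Let $f$ range over a finite set of generators of $K[X]$ that includes the $z_i$. The elements $\tau(f)/f$ lie in one standard étale neighbourhood of the origin over $\mathcal O_{(E,u)}[s_1,\dots,s_d]$. So they are quotients of polynomials in $s_1,\dots,s_d,w$ with constant term $1$, where
$$w=G(s_1,\dots,s_d,w),\qquad G\in(s_1,\dots,s_d,w^2).$$

Choose $\varpi\in F$ with $v(\varpi)$ positive and sufficiently large in $\Delta$. Substitute $s_i=\varpi^2c_is$ and $w=\varpi w'$. This gives a Hensel equation for $w'$ over the valuation ring of $v$, and all the polynomials above acquire $v$-integral coefficients. We obtain a disc over $(E,v)$. Lemma 4.1, applied to numerators and denominators, gives
$$v(D_\alpha f)\ge v(f)-2|\alpha|\,v(\varpi)\qquad(f\in F).\tag{3}$$

Let $\Delta'\subseteq\Delta$ be the convex subgroup generated by $v(\varpi)$, and let $u'$ be the corresponding coarsening. Each term of a polynomial $P\in K[y]$ is an $\mathbb F_p$-linear combination of the $D_\alpha P$. By (3), the monomials in $y$ are therefore $u'$-orthogonal. So $F/K$ is Abhyankar for $u'$, and it is separated for $u'$ by Lemma 2.3. Thus every $\Delta(W,f)$ lies in $\Delta'$. Hence $\Delta=\Delta'$, and $\Delta=\Delta(W,f)$ for some $W$ and $f$.

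Let $f_1,\dots,f_m$ be a $u$-orthogonal basis of $W+Kf$. Lemma 2.3(2) and (3) give $\beta\in\Delta$ with
$$v\Big(\sum a_jf_j\Big)\le\min_j v(a_jf_j)+\beta\qquad(a_j\in K).$$
So on $W+Kf$ the valuation $v$ is within $\beta$ of a norm with an orthogonal basis. For that norm, $f$ has a best approximation in $W$. Therefore no element greater than $\beta$ lies in $\Delta(W,f)$. This contradicts $\Delta(W,f)=\Delta\neq0$. ∎

### 4.3. Base change

Choose a decreasing sequence $(\varepsilon_\nu)$ coinitial in $\Gamma_{>0}$. Take ultrapowers along a nonprincipal ultrafilter on $\mathbb N$. Let $\Gamma^\sharp$ be the quotient of ${}^*\Gamma$ by the subgroup of elements smaller in absolute value than every $\varepsilon_\nu$. Then $\Gamma\subseteq\Gamma^\sharp$, and $(\varepsilon_\nu)$ is coinitial in $\Gamma^\sharp_{>0}$.

We again write $u$ for the resulting valuation ${}^*F^\times\to\Gamma^\sharp$, which is a coarsening of ${}^*v$. Put
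$$K^\sharp={}^*K,\qquad F_1=FK^\sharp\subseteq{}^*F.$$
Then $F_1$ is the function field of $X_{K^\sharp}$, and $(F_1,{}^*v)$ is admissible. By (F1) and Lemma 2.1, $(K^\sharp,u)$ is henselian and defectless with divisible value group, and $F_1u/K^\sharp u$ is regular.

Let $W\subseteq K[X]$ be a subspace with basis $f=(f_1,\dots,f_n)^{\mathsf T}$. By (2), there are lower unitriangular matrices $g_\nu$ over $K$ such that
$$u\big((g_\nu f)_i\big)\ge u(f_i+w)-\varepsilon_\nu\quad\text{for all }w\in\langle f_1,\dots,f_{i-1}\rangle_K.$$
Let $g$ be the class of $(g_\nu)$ and put $e=gf$. Each $e_i$ has maximal value in $f_i+\langle f_1,\dots,f_{i-1}\rangle_{K^\sharp}$. Hence $e$ is an orthogonal basis of $W\otimes K^\sharp$.

Put $\gamma_i=u(e_i)$. It differs from $u((g_\nu f)_i)$ by at most $\varepsilon_\nu$, so it lies in the closure $\widehat\Gamma$ of $\Gamma$ in $\Gamma^\sharp$. Define
$$\mathcal F_\varepsilon=\{h\in U(K): u((hf)_i)\ge\gamma_i-\varepsilon\text{ for all }i\}.$$
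These sets are nonempty. By orthogonality of $e$, for $h\in\mathcal F_\varepsilon$ the entry $(i,j)$ of $hg^{-1}$ has value at least $\gamma_i-\gamma_j-\varepsilon$. The same holds for $gh^{-1}$ with $C\varepsilon$ in place of $\varepsilon$.

**Lemma 4.3.** *Let $\varphi$ be a disc over an extension $(E,u)$ of $(F_1,u)$ with $uE\subseteq\Gamma^\sharp$. Extend $\varphi$ linearly over $K^\sharp$. Then $\varphi(a)\in aR$ for every $a\in K^\sharp[X]$.*

*Proof.* Write $e=(gh^{-1})(hf)$ with $h\in\mathcal F_\varepsilon$. By Lemma 4.1, every coefficient of $\varphi(e_i)$ has value at least $\gamma_i-C\varepsilon$. Since $\varepsilon$ is arbitrary, it has value at least $\gamma_i$. The claim follows from orthogonality and Lemma 2.2. ∎

### 4.4. The Abhyankar case

**Proposition 4.4.** *The extension $(F_1,u)/(K^\sharp,u)$ is not Abhyankar.*

*Proof.* Suppose that it is. We construct a disc that violates Lemma 4.3.

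If $(F,u)/(K,u)$ were separated, orthogonal bases over $K$ would remain orthogonal over $K^\sharp$. Then $\operatorname{gr}F_1$ would be a localization of $\operatorname{gr}F\otimes_{\operatorname{gr}K}\operatorname{gr}K^\sharp$. This would make $F/K$ Abhyankar for $u$, contrary to Lemma 4.2. So $F/K$ is not separated for $u$.

Write $F_1=K^\sharp(y,\eta)$ as in Lemma 2.3. Choose a finite-dimensional $W\subseteq K[X]$ such that:

* $W$ has no $u$-orthogonal basis over $K$;
* $W$ generates $K[X]$ and contains the $z_i^{\pm1}$;
* $\eta$ and the $y_i$ are quotients of elements of $W\otimes K^\sharp$.

We use the notation of §4.3. Fix a decomposition $\widehat\Gamma=uK\oplus\Gamma'$. After scaling the $f_i$ by elements of $K$, we have $\gamma_i\in\Gamma'$.

*Step 1: a model.* Let $\Lambda$ be the group generated by the $\gamma_i$. Adjoin to $F_1$ variables $\sigma$ whose values form a basis of $\Lambda$, and write $\sigma^\gamma$ for the monomial of value $\gamma\in\Lambda$. Put
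$$B=K^\sharp(\sigma),\qquad F_2=F_1(\sigma),\qquad \mathbf x_i=e_i/\sigma^{\gamma_i},\qquad A=\mathcal O_B[\mathbf x_1,\dots,\mathbf x_n].$$
The $\mathbf x_i$ are orthogonal units over $B$. So $A$ is generated by the elements of nonnegative value in $W\otimes B$, and it does not depend on the choice of $g$. By (F3), its relations are generated in degrees at most some $D$.

Let $\mathfrak p$ be the centre of $u$ on $A$. The ring $A_{\mathfrak p}$ contains every quotient of elements of $W\otimes B$ that has nonnegative value. It therefore contains $\eta$ and the Gauss valuation ring $\mathcal O_{B(y)}$. Hence $A_{\mathfrak p}=\mathcal O_{F_2}$, which is essentially étale over that Gauss ring. So the special fibre $Z\subseteq\mathbb A^n_{Bu}$ of $\operatorname{Spec}A$ is smooth of dimension $d$ at the residue $\bar{\mathbf x}$ of $\mathbf x$.

*Step 2: an action of $\mathbb G_a$ on $Z$.* Let $I$ be the space of polynomial relations over $K$ of degree at most $D$ among $f_1,\dots,f_n$. Let $\xi\in V(K)$ be a Plücker vector of $I$. Here $V$ is the appropriate exterior power of the space of polynomials in $T_1,\dots,T_n$ of degree at most $D$.

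The group $U$ acts by $(hP)(T)=P(h^{-1}T)$, so that $hI$ is the space of relations among the entries of $hf$. Give the coefficient of $T^\alpha$ the weight $-\sum\alpha_i\gamma_i$, and give $V$ the induced weights. The action is homogeneous, and it is unitriangular for a suitable order of the coordinates.

Multiply $\xi$ by an element of $K$, and shift all the weights of $V$ by one element of $\Gamma'$, so that $\mu(g\xi)=0$. By §4.3, the sets $\mathcal F_\varepsilon$ satisfy the hypotheses of Proposition 3.3. Let $S,\xi_0,\delta$ be as given there.

An element $h\in\bigcap_\varepsilon\mathcal F_\varepsilon$ would make $hf$ an orthogonal basis of $W$ over $K$. Hence $S\neq1$.

Choose $h_\nu\in\mathcal F_{\varepsilon_\nu}$ with $\mu(h_\nu\xi-\xi_0)\ge\delta$, and replace $g$ by the class of $(h_\nu)$. All weights lie in the closure of $\Gamma$, so the inequalities pass to the ultrapower. The new $gf$ is again orthogonal with values $\gamma_i$, and
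$$\mu(g\xi)=0,\qquad \mu(g\xi-\xi_0)>0.$$
Consequently $\bar\xi_0$ is a Plücker vector of the reduction of the relations of degree at most $D$ among the $\mathbf x_i$. These relations generate the ideal of $Z$. Since $S$ fixes $\bar\xi_0$, its linear action on $\mathbb A^n$ preserves $Z$.

Choose an embedding $\lambda:\mathbb G_a\to S$ and put $c(s)=\lambda(s)\bar{\mathbf x}$. The coordinates of $\bar{\mathbf x}$ are linearly independent over $Bu$, so $c$ is a nonconstant polynomial map. At every point of its image, $Z$ is smooth of dimension $d$.

*Step 3: lifting the orbit.* Lift $c$ to $\tilde c\in\mathcal O_{F_2}[s]^n$ with $\tilde c(0)=\mathbf x$. Let $G$ be a column of generators of the relations of $A$, and let $J(s)$ be its Jacobian matrix at $\tilde c(s)$. The reduction of $J$ has rank $n-d$ at every point of the affine line. By the Smith normal form, there are matrices $P,Q$ over $\mathcal O_{F_2}[s]$ such that $PJQ$ reduces to the identity of size $n-d$.

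Up to sign, the system
$$P(s)\,G\big(\tilde c(s)+Q(s)w\big)=0$$
has the form
$$w=a_0(s)+a_1(s)w+(\text{terms of degree at least }2\text{ in }w).$$
Here $a_0(0)=0$, all coefficients are integral, and those of $a_0$ and $a_1$ have value at least some $\delta_1>0$.

Adjoin variables $\varpi,\rho$ with $u(\varpi)=\delta_1/2$ and with $u(\rho)>0$ sufficiently small. Let $E$ be the henselization for $v$. Replace $s$ by $s/\rho$ and $w$ by $\varpi w$, and divide by $\varpi$. The right-hand side now has all its coefficients in $\mathfrak m$. By Hensel's lemma there is a solution $w\in R^{n-d}$ with $w(0)=0$. Put
$$\psi=\tilde c(s/\rho)+\varpi\,Q(s/\rho)\,w\ \in\ \tilde c(s/\rho)+\mathfrak mR^n.$$

Near $(0,\mathbf x)$, the equations $P(s/\rho)G(T)=0$ define a smooth $E$-scheme of dimension $d+1$ that contains $\mathbb A^1\times X_E$. The two schemes therefore agree near that point. So $\psi$ is a point of $X$ over $E[[s]]$, and it defines a homomorphism $\varphi:K[X]\to R\otimes E$.

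We check that $\varphi$ is a disc. Choose $b_i\in B$ with $u(b_i)=u(z_i)$. Both $z_i/b_i$ and its inverse are linear forms in $\mathbf x$ over $\mathcal O_B$. Along $c$ their reductions are mutually inverse polynomials, hence constants. So $\varphi(z_i)\in z_iR$ when $u(\rho)$ is small enough.

Lemma 4.3 now gives $\psi\in R^n$. But $c$ is nonconstant, so $\tilde c(s/\rho)$ has a coefficient of negative value. This is a contradiction. ∎

### 4.5. Passage to a maximal field

*Proof of Theorem 1.3.* For every $\gamma\in\Gamma^\sharp$, adjoin to $F_1$ a variable $\sigma_\gamma$ of $u$-value $\gamma$. Put $K_2=K^\sharp((\sigma_\gamma)_\gamma)$ and $F_2=F_1((\sigma_\gamma)_\gamma)$. Both fields have value group $\Gamma^\sharp$.

By Proposition 4.4, the fraction field of $\operatorname{gr}F_1$ has transcendence degree $r_1<d$ over that of $\operatorname{gr}K^\sharp$. This extension is separable, because $F_1u/K^\sharp u$ is regular and $uK^\sharp$ is divisible. Adjoining variables preserves both properties. Since $\operatorname{gr}F_2=F_2u\otimes_{K_2u}\operatorname{gr}K_2$, the extension $F_2u/K_2u$ is separable of transcendence degree $r_1$.

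Let $M$ be a maximal immediate extension of $(K_2,u)$, and form $N=F_2M$ inside a common valued extension. The orthogonal bases of §4.3 remain orthogonal over $K_2$. They also remain orthogonal over $M$, since $\operatorname{gr}M=\operatorname{gr}K_2$. It follows that $N$ is the function field of $X_M$ and that $N/F_2$ is immediate for $u$. In particular $v$ extends to $N$ with the same residue field, so the henselization $E$ of $(N,v)$ is admissible.

The extension $(N,u)/(M,u)$ has transcendence degree $d$ and satisfies the hypotheses of (N). We show that it does not satisfy the conclusion.

Suppose that it does. Take generators of $K[X]$ that include the $z_i^{\pm1}$, and scale them by elements of $M$ to have value $0$. Let $A\subseteq\mathcal O_N$ be the $\mathcal O_M$-algebra they generate. By (F3), the inclusion factors as
$$A\to A'\to\mathcal O_N$$
with $A'$ smooth over $\mathcal O_M$.

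Let $\mathfrak q$ be the centre of $u$ on $A'$. Its residue field is separable over $Mu$, of transcendence degree $r'\le r_1$. After localizing $A'$, we may therefore choose étale coordinates $w_1,\dots,w_m$ with $w_i\in\mathfrak q$ for $i>r'$. Let $b_i\in\mathcal O_N$ be their images. Choose $\varpi\in M^\times$ with $0<u(\varpi)\le u(b_i)$ for all $i>r'$. Send
$$w_i\mapsto b_i\quad(i\le r'),\qquad w_i\mapsto b_i(1-s/\varpi)\quad(i>r').$$
By étaleness this extends to a homomorphism $A'\to R$ that agrees with the given one at $s=0$. It yields a disc $\varphi$ over $(E,u)$, which we extend linearly over $M$. By Lemma 4.3 and orthogonality over $M$, the element $\varphi(a)/a$ is a unit of $R$ for every nonzero $a\in M[X]$.

Now evaluate at $s=\varpi$. The $w_i$ with $i>r'$ go to $0$, so the image of $M[X]$ has transcendence degree at most $r'<d$ over $M$. Hence some nonzero $a\in M[X]$ goes to $0$. This is impossible, since $\varphi(a)/a$ is a unit. ∎

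### 4.6. Decidability of first-order theories

*Proof of Theorem 1.1.* We use Greenberg's theorem [Gr]: a henselian discretely valued field is existentially closed in its completion, provided that the completion is separable over it.

The field $\mathbb F_q((t))$ is a model of $T_q$ by [DK]. So is $\mathbb F_q(t)^h$. It is henselian and defectless, and it inherits optimal approximation because it is dense and existentially closed in $\mathbb F_q((t))$.

Let $K\subseteq L$ be models of $T_q$. Fix a prime $\ell\ne p$. In any model, the valuation ring is defined by $\exists y\ y^\ell=1+tx^\ell$. Also, $x\notin\mathcal O$ if and only if $x\neq0$ and $1/(tx)\in\mathcal O$. So the inclusion respects the valuations.

We show that $K$ is existentially closed in $L$. Let $w$ be the coarsening of $v$ by $\mathbb Z\,v(t)$. Replacing the pair by an ultrapower, we may assume that $w$ is nontrivial on $K$. Then $(K,w)$ is henselian and defectless, has divisible value group, and has optimal approximation.

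The residue fields $Kw\subseteq Lw$ are henselian defectless discretely valued fields with completion $\mathbb F_q((t))$. They have $t$ as a $p$-basis, so the completion is separable over them. By Greenberg's theorem, $Kw$ is existentially closed in $Lw$. By (N) and Theorem 1.3, $K$ is existentially closed in $L$.

By Robinson's test, $T_q$ is model complete. The model $\mathbb F_q(t)^h$ embeds in every model, so $T_q$ is complete and Item 3 holds. A complete recursive theory is decidable, which gives Item 1. In a field, every existential formula is equivalent to the solvability of a system of equations, which gives Item 2. ∎

*Proof of Corollary 1.2.* The rings in question are the quotients $\mathcal O/a\mathcal O$, where $\mathcal O=\mathbb F_q[[t]]$ and $a$ is a nonzero element of $t\mathcal O$. They are interpreted in $\mathbb F_q((t))$ uniformly in $a$. ∎

## 5. Appendix: Abhyankar extensions

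*Proof of Lemma 2.3.* We use the following consequence of the generalized stability theorem [K2, KK]. Suppose that $K$ is defectless, $F/K$ is a finitely generated Abhyankar extension, $uF/uK$ is torsion-free, and $Fu/Ku$ is separable. Then there is a transcendence basis $y$ with orthogonal monomials such that $F$ lies in the absolute inertia field of $K(y)$. Thus $\mathcal O_F$ is essentially étale over $\mathcal O_{K(y)}$, and a standard étale presentation gives $\eta$ and $H$.

(1) For nonzero $f\in K[y]$, orthogonality shows that $\tau(f)/f$ is a polynomial with integral coefficients and constant term $1$. So (1) holds on $K(y)$. By Hensel's lemma, $\tau(\eta)\in\mathcal O_{F^h}\langle s_1,\dots,s_d\rangle$. Hence (1) holds for the units of $\mathcal O_F$. It holds on all of $F$ because $uF=uK(y)$.

(2) Let $\mathfrak k\subseteq\mathfrak f$ be the fraction fields of $\operatorname{gr}K\subseteq\operatorname{gr}F$. The ring $\operatorname{gr}F$ is a Laurent polynomial ring over $Fu\otimes_{Ku}\operatorname{gr}K$. So $\mathfrak f/\mathfrak k$ is finitely generated and regular, and the initial forms of the $y_i$ are a separating transcendence basis.

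By (1), $\tau$ induces the corresponding Taylor expansion on $\mathfrak f$. The ring $\mathfrak f\otimes_{\mathfrak k}\mathfrak f$ is a Noetherian domain. It therefore embeds in its completion along the diagonal, which is $\mathfrak f[[s_1,\dots,s_d]]$. So the Taylor expansions of the initial forms of $f_1,\dots,f_m$ are linearly independent over $\mathfrak f$. Some $m\times m$ minor of their coefficients is then nonzero, which is (2).

(3) First, every $c\in F$ has a best approximation in $K$. Otherwise $c$ is a limit of a pseudo-Cauchy sequence in $K$ that has no limit in $K$. By [Ka, Theorems 2 and 3], either $K(c)/K$ is immediate and transcendental, or $K$ has a proper immediate algebraic extension. The first is impossible because $F/K$ is Abhyankar. The second is impossible because $K$ is henselian and defectless.

Now let $f_1,\dots,f_m$ be orthogonal and let $f\in F$. By (2), there are $c_j\in F$ with $D_{\alpha_i}f=\sum_jc_jD_{\alpha_i}f_j$ for all $i$. For $a\in K^m$, apply the $D_{\alpha_i}$ to $f-\sum a_jf_j$. Items (1) and (2) give
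$$\min_j u\big((c_j-a_j)f_j\big)\ \ge\ u\Big(f-\sum_j a_jf_j\Big).$$
Let $b_j\in K$ be a best approximation of $c_j$. Then $u(b_j-a_j)\ge u(c_j-a_j)$, and so
$$u\Big(f-\sum_j b_jf_j\Big)\ \ge\ u\Big(f-\sum_j a_jf_j\Big).$$
Thus $f$ has a best approximation in the span of the $f_j$. Induction on the dimension gives (3). ∎

## References

[ABHS] L. Alpöge, M. Bhargava, W. Ho, A. Shnidman, *Rank stability in quadratic extensions and Hilbert's tenth problem for the ring of integers of a number field*, arXiv:2501.18774.

[ADF] S. Anscombe, P. Dittmann, A. Fehm, *Axiomatizing the existential theory of $\mathbb F_q((t))$*, Algebra Number Theory 17 (2023).

[AF1] S. Anscombe, A. Fehm, *The existential theory of equicharacteristic henselian valued fields*, Algebra Number Theory 10 (2016).

[AF2] S. Anscombe, A. Fehm, *Existential fragments of theories of henselian valued fields*, arXiv:2601.17395.

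[BB] M. Bhargava, A. Burungale, *Hilbert's tenth problem over number fields*, arXiv:2612.08971.

[BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron Models*, Springer, 1990.

[CGP] B. Conrad, O. Gabber, G. Prasad, *Pseudo-reductive Groups*, 2nd ed., Cambridge University Press, 2015.

[Di] P. Dittmann, *Existential theories of henselian valued fields under a formal smoothness assumption*, arXiv:2602.20736.

[DK] L. van den Dries, F.-V. Kuhlmann, *Images of additive polynomials in $\mathbb F_q((t))$ have the optimal approximation property*, Canad. Math. Bull. 45 (2002).

[DS] J. Denef, H. Schoutens, *On the decidability of the existential theory of $\mathbb F_p[[t]]$*, Fields Inst. Commun. 33 (2003).

[EGA] A. Grothendieck, *Éléments de géométrie algébrique IV, troisième partie*, Publ. Math. IHÉS 28 (1966).

[GMO] A. Garreta, A. Miasnikov, D. Ovchinnikov, *Studying the Diophantine problem in finitely generated rings and algebras via bilinear maps*, arXiv preprint, 2018.

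[Gr] M. Greenberg, *Rational points in Henselian discrete valuation rings*, Publ. Math. IHÉS 31 (1966).

[K1] F.-V. Kuhlmann, *Elementary properties of power series fields over finite fields*, J. Symbolic Logic 66 (2001).

[K2] F.-V. Kuhlmann, *Elimination of ramification I: the generalized stability theorem*, Trans. Amer. Math. Soc. 362 (2010).

[K3] F.-V. Kuhlmann, *The algebra and model theory of tame valued fields*, J. reine angew. Math. 719 (2016).

[Ka] I. Kaplansky, *Maximal fields with valuations*, Duke Math. J. 9 (1942).

[Ke] K. Kedlaya, *Semistable reduction for overconvergent $F$-isocrystals, IV*, Compos. Math. 147 (2011).

[KK] H. Knaf, F.-V. Kuhlmann, *Abhyankar places admit local uniformization in any characteristic*, Ann. Sci. École Norm. Sup. 38 (2005).

[KP] P. Koymans, C. Pagano, *Hilbert's tenth problem via additive combinatorics*, arXiv:2412.01768.

[OAI] OpenAI, *Hilbert's tenth problem over the rational numbers*, preprint, 2026.

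[RG] M. Raynaud, L. Gruson, *Critères de platitude et de projectivité*, Invent. Math. 13 (1971).

[Te] M. Temkin, *Inseparable local uniformization*, J. Algebra 373 (2013).
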